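# Sharp Thresholds in Random Regular Graphs and Hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp threshold theorem for all monotone properties of the random $d$-regular $k$-graph on $n$ vertices, where $k\mid n$. It covers the degrees $d=O(\log n)$, at which comparison with the Erdős–Rényi model breaks down. Let $G$ and $H$ be independent random regular graphs of fixed degrees $d\ge3$ and $d+1$. We show that, outside an event of probability $o(1)$, an increasing property can hold for $G$ and fail for $H$ only if $G$ has more short cycles of some length. A similar statement holds for $k$-graphs. For $1\ll d=n^{o(1)}$, every monotone property of $k$-graphs has a threshold window of width $O(1+d\log d/\log n)$, and this order is best possible.

## 1 Introduction

### 1.1 Background

Fix $k\ge2$. A *$k$-graph* on $[n]$ is a family of $k$-element subsets of $[n]$, called edges. We write $\mathbb R(n,d)=\mathbb R^{(k)}(n,d)$ for a uniformly random $k$-graph on $[n]$ in which every vertex has degree $d$. Throughout, **$n\to\infty$ through multiples of $k$**, so that all degrees are available. An event holds *a.a.s.* if its probability tends to 1, and $a\ll b$ means $a=o(b)$.

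A *property* is a family of $k$-graphs closed under isomorphism. It may depend on $n$ in any way. It is *increasing* if adding edges preserves it.

For binomial random graphs and hypergraphs, Friedgut [13] proved that an increasing property has a sharp threshold unless it is governed by subgraphs of bounded size. Thus, once local obstructions are excluded, a property that holds with probability bounded away from zero holds a.a.s. after a slight increase of the density.

Kim and Vu [20] proposed to carry results of this kind to the regular model by coupling. For $\log n\ll d\ll n^{k-1}$, Dudek, Frieze, Ruciński and Šileikis [11] embedded into $\mathbb R(n,d)$ an Erdős–Rényi $k$-graph of asymptotically the same density. For graphs, the two-sided coupling was completed by Behague, Il'kovič and Montgomery [4], following work of Gao, Isaev and McKay [16] and others.

As explained in [11], this approach cannot reach $d=O(\log n)$, because the degrees of the Erdős–Rényi model then fluctuate too much. In that range the step from positive to high probability has been made one property at a time. The usual tools are small subgraph conditioning [24, 18] and arguments tailored to the problem, as in [10]. Here we make this step for all increasing properties at once.

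### 1.2 The Main Results

A *cycle of length $\ell$* in a $k$-graph $G$ is a cycle with $2\ell$ nodes in its vertex–edge incidence graph. Let $Z_\ell(G)$ be the number of such cycles. Let $r=r(k)$ be the least integer such that
$$\log D!>(1-1/k)\,D\log D\qquad\text{for all }D\ge r .$$
We have $r(2)=3$, and $k<r\le\lceil e^k\rceil$ in general.

For fixed $d$, a property such as containing a triangle has a nontrivial limiting probability at every degree $d\ge3$. Our first theorem shows that short cycles are the only cause of such behavior.

**Theorem 1.** *Fix $k\ge2$, $d\ge r$ and $s\ge r-1$. If $k=2$, allow also $s=1$. Let $G=\mathbb R(n,d)$ and $H=\mathbb R(n,d+s)$ be independent, and let $L=L(n)\to\infty$ arbitrarily slowly. Then, for every increasing property $\mathcal P$,*
$$\mathbb P\big(G\in\mathcal P,\ H\notin\mathcal P,\ Z_\ell(G)\le Z_\ell(H)\text{ for all }\ell\le L\big)\to0 .$$

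So two independent samples whose cycle counts are in the right order behave as though one contained the other. When the degree grows, the cycles no longer matter.

**Theorem 2.** *Fix $k\ge2$, and suppose that*
$$1\ll d=n^{o(1)}\qquad\text{and}\qquad \frac{d\log d}{\log n}\ll s\le d .$$
*Assume that $s\ge6$ if $k=2$, and that $s\to\infty$ if $k\ge3$. If an increasing property holds for $\mathbb R(n,d)$ with probability bounded away from zero, then it holds a.a.s. for $\mathbb R(n,d+s)$.*

In particular, every threshold in the range $1\ll d=n^{o(1)}$ is sharp. For example, let $1\ll d\ll\log n/\log\log n$, and take any isomorphism-closed family containing one percent of all $d$-regular graphs. Then almost every $(d+6)$-regular graph has a spanning subgraph in that family.

Section 5 shows that the term $d\log d/\log n$ cannot be improved, and that the condition $s\to\infty$ is needed for $k\ge3$.

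### 1.3 Comparison with Earlier Work

Contiguity [24, 18] and the monotone couplings in [15, 17] show that an increasing graph property which holds a.a.s. continues to hold at larger degrees. They do not raise a probability of $1/2$ towards 1. For that one must use invariance under isomorphism. As in [13], we exploit the fact that invariant functions of low degree are very restricted. Invariant polynomials of regular graphs have also been studied, for a different purpose, by Yu [25].

The new difficulty is to obtain low degree. In a product space, averaging over sprinkled edges damps the high Fourier levels. Here we can only sprinkle whole perfect matchings $M_1,M_2,\dots$, and averaging a function over $M_2,M_3$ need not make it any smoother in $M_1$. We show that it does so when the function depends only on the sum $M_1+M_2+M_3$. The reason is that the sum has many other decompositions, and passing to a random one resamples a positive fraction of $M_1$.

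We also need a second moment estimate for such decompositions. For fixed degrees it is due to Janson [18] for cubic graphs and to Frieze and Pérez-Giménez [14] for hypergraphs; see also [2]. The condition defining $r$, and the use of the Bristiel–Caputo inequality [7] in this calculation, appear in [14]. We prove a version that allows growing degrees and arbitrarily prescribed short cycles.

### 1.4 Graphs of Fixed Degree

Theorem 1 has the following consequences.

**Corollary 3.** *Let $k=2$, fix $d\ge3$, and let $\mathcal P$ be increasing.*

1. *We have $\mathbb P(\mathbb R(n,d)\in\mathcal P)\,\mathbb P(\mathbb R(n,d+1)\notin\mathcal P)\le2e^{-3(d-1)/8}+o(1)$.*
2. *Suppose there is $\varepsilon>0$ such that, for every fixed $g$,*
$$\liminf_{n\to\infty}\mathbb P(\mathbb R(n,d)\in\mathcal P\mid\text{girth}>g)\ge\varepsilon.$$
*Then $\mathbb R(n,d+1)\in\mathcal P$ a.a.s.*
3. *For every fixed $q\ge3$,*
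$$\mathbb P(\mathbb R(n,d)\text{ is not $q$-colorable})\;\mathbb P(\mathbb R(n,d+1)\text{ is $q$-colorable})\to0 .$$

Part 3 is the regular counterpart of the theorem of Achlioptas and Friedgut [1]. The colorability threshold itself was bounded in [19] and located for large $q$ in [8].

### 1.5 Structure of the Paper

In Section 2 we sort configurations by their short cycles, state four lemmas, and deduce the results above. The central one is Lemma 7. It says that sprinkling turns a positive fraction of one class into almost all of another. Section 3 proves the other three lemmas by counting, and Section 4 proves Lemma 7.

## 2 Proofs of Theorems 1 and 2

### 2.1 Configurations and Their Short Cycles

Put $\Delta=d+s$, and let $L$ satisfy
$$L\to\infty,\qquad \Delta^L=n^{o(1)}. \tag{1}$$
Set $T=(k\Delta)^{2L}=n^{o(1)}$. The estimates below are uniform over degrees $D\le\Delta$ and over the profiles and types defined next.

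To form a *configuration* of degree $D$, give each vertex $D$ *points*, so that there are $N=nD$ points in all. Take $N/k$ labeled edges with $k$ *slots* each, and choose a bijection $\sigma$ from slots to points. The pairs of $\sigma$ are called *links*. They form the incidence multigraph, whose *nodes* are the vertices and the edges.

A function is *invariant* if it is unchanged by relabeling the vertices, the edges, the points of a vertex or the slots of an edge. A uniform configuration, conditioned to have no repeated edge and no edge with a repeated vertex, gives $\mathbb R(n,D)$. We say that a configuration has $\mathcal P$ if it does so after we discard edges with repeated vertices and surplus copies of edges.

A *coloring with profile* $\mathbf d=(d_1,\dots,d_b)$, where $d_i\ge1$ and $\sum d_i=D$, colors the edges so that each vertex has $d_i$ points in edges of color $i$. In a uniform colored configuration, the color classes are independent uniform configurations of degrees $d_i$. The profile $(1,\dots,1)$ thus gives a sum of independent uniform perfect matchings.

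A cycle is *short* if its length is at most $L$, and we write $Z=(Z_1,\dots,Z_L)$. The union $\Gamma$ of the short cycles is the *skeleton*. A configuration is *clean* if

- its short cycles are disjoint and there are at most $T$ of them, and
- no path of at most $2L$ links outside $\Gamma$ joins two nodes of $\Gamma$.

The *type* of a clean colored configuration is the isomorphism class of its colored skeleton. Any two skeletons of the same type differ by a relabeling. For invariant functions we may therefore condition on a particular skeleton instead of its type.

Let $p_D(z)$ be the fraction of clean configurations of degree $D$ with $Z=z$ that have $\mathcal P$. Set $p_D(z)=0$ if $\sum z_\ell>T$. Finally, let $\ell_0=3$ for $k=2$ and $\ell_0=2$ for $k\ge3$, and put
$$\lambda_\ell=\lambda_\ell(D)=\frac{(k-1)^\ell(D-1)^\ell}{2\ell},\qquad \delta_\ell=(b-1)\Big(\frac{-1}{D-1}\Big)^\ell .$$

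The first lemma is a variant of the usual Poisson approximation (compare [23]). Here and below, two laws are *close* if their total variation distance is $o(1)$.

**Lemma 4.** *Let $r\le D\le\Delta$.*

*(a) A uniform colored configuration is a.a.s. clean. Its counts of the various colored short cycles are jointly close to independent Poisson variables. For a given profile, each colored cycle that the profile permits has a positive mean independent of $n$. The means for length $\ell$ add up to $\lambda_\ell(1+\delta_\ell)$.*

*(b) $\mathbb R(n,D)$ is a.a.s. clean. Its vector $Z$ is close to a vector of independent Poisson variables, with means $\lambda_\ell$ for $\ell\ge\ell_0$ and $0$ for $\ell<\ell_0$.*

The next two lemmas apply to all cycle counts, however atypical.

**Lemma 5.** *Let $r\le D\le\Delta$. Among the clean colored configurations of any given profile and type, the fraction having $\mathcal P$ is $p_D(z)+o(1)$, where $z$ is the cycle count vector of that type.*

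**Lemma 6.** *Let $r\le D'\le D-2$ and $D\le\Delta$. If $z'\le z$ coordinatewise and $\sum z_\ell\le T$, then $p_{D'}(z')\le p_D(z)+o(1)$.*

**Lemma 7.** *Let $d\ge r$, and construct $G\subset H$ in one of the following ways.*

*(a) Assume $s\ge r-1$ and $sL\gg d$. Take $d+s$ independent uniform perfect matchings. Let $G$ be the sum of the first $d$, and $H$ the sum of all of them.*

*(b) Assume that $k=2$, $s=1$ and $d$ is fixed. Let $G$ be a uniform configuration of degree $d$, and obtain $H$ by adding an independent uniform perfect matching.*

*Then*
$$\mathbb E\Big[p_d(Z(G))\,\big(1-p_{d+s}(Z(H))\big)\Big]\to0 .$$

### 2.2 Deduction of the Results

*Proof of Theorem 1.* Decreasing $L$ enlarges the event, so we may assume (1). Put $F(z,z')=p_d(z)(1-p_{d+s}(z'))$. By Lemma 4(b), the probability in question equals
$$\mathbb E_\Pi[F(z,z');\,z\le z']+o(1).$$
Under $\Pi$, the vectors $z$ and $z'$ are independent and have the Poisson laws of Lemma 4(b) for degrees $d$ and $d+s$.

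Now consider the nested pair of Lemma 7. By Lemma 4(a), its cycle counts are close to the law $\Pi'$ of $(U,U+V)$. Here all $U_\ell,V_\ell$ are independent Poisson variables, whose means $\alpha_\ell,\beta_\ell$ are positive for $\ell\ge2$ and satisfy
$$\alpha_\ell=\lambda_\ell(d)+O((k-1)^\ell),\qquad \alpha_\ell+\beta_\ell=\lambda_\ell(d+s)+O((k-1)^\ell).$$
Lemma 7 gives $\mathbb E_{\Pi'}F\to0$.

We compare the $\ell$-th coordinates of $\Pi$ and $\Pi'$. A Poisson variable with large mean $x$ has entropy $\frac12\log(2\pi ex)+O(1/x)$. So the mutual information of $U_\ell$ and $U_\ell+V_\ell$ is $O((\alpha_\ell+1)/\beta_\ell)$, which decays geometrically in $\ell$. Also, Poisson laws with means $x$ and $x'$ have total variation distance $O(|x-x'|/\sqrt x)$. Since $d>k$, these facts and Pinsker's inequality show that the distance between the $\ell$-th coordinates decays geometrically.

Given $\varepsilon>0$, choose a constant $L_0$ such that these distances sum to at most $\varepsilon$ over $\ell>L_0$. Choose a finite set of values of the first $L_0$ coordinates with $\Pi$-probability at least $1-\varepsilon$. Every such value that is possible under $\Pi$ and satisfies $z\le z'$ has positive $\Pi'$-probability, independent of $n$. Both laws are products over $\ell$, so
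$$\mathbb E_\Pi[F;\,z\le z']\le2\varepsilon+C(\varepsilon)\,\mathbb E_{\Pi'}F=2\varepsilon+o(1).\qquad\square$$

*Proof of Theorem 2.* Choose $d/s\ll L\ll\log n/\log d$, so that (1) holds. Put $a=\lfloor s/3\rfloor$. Let $G\subset H$ be sums of $d+a$ and $d+2a$ independent perfect matchings. Let $R_0=\mathbb R(n,d)$ and $R_1=\mathbb R(n,d+s)$ be independent of them.

In each of these models, the Poisson mean of $Z_\ell$ at degree $D$ is
$$\frac{(k-1)^\ell}{2\ell}\big((D-1)^\ell+O(D)\big)\qquad(\ell\ge\ell_0).$$
In each of the pairs $(R_0,G)$ and $(H,R_1)$, the two means therefore differ by at least $(k-1)^\ell a(D-1)^{\ell-1}/(4\ell)$, where $D$ is the larger degree. By Lemma 4 and Chebyshev's inequality, the second count exceeds the first by at least half of this amount for all $\ell_0\le\ell\le L$, except with probability
$$o(1)+O\Big(\sum_{\ell\ge\ell_0}\frac{\ell}{a^2(d-1)^{\ell-2}}\Big)=o(1). \tag{2}$$

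Suppose that $\mathbb P(R_0\in\mathcal P)\ge\varepsilon$. Then $p_d(Z(R_0))\ge\varepsilon/2$ with probability at least $\varepsilon/3$. By (2) and independence, a.a.s. there exists $z\le Z(G)$ with $p_d(z)\ge\varepsilon/2$. Lemma 6 gives $p_{d+a}(Z(G))\ge\varepsilon/3$ a.a.s. Lemma 7(a) then yields
$$p_{d+2a}(Z(H))\to1\quad\text{in probability}. \tag{3}$$

Note that $Z_1(H)=0$. For $k\ge3$, (2) thus gives $Z(H)\le Z(R_1)$ a.a.s. By (3), Lemma 6 and Lemma 4(b), we get $R_1\in\mathcal P$ a.a.s.

For $k=2$ we must first remove the double edges. A.a.s. $H$ is clean and $z=Z(H)$ satisfies $2\le z_2=O(d^2)$. Take a skeleton $\Gamma$ with these counts, and group its double edges into pairs and at most one triple. In a group with double edges $u_iv_i$, indexed cyclically, relink the second copy of $u_iv_i$ so that it joins $v_i$ to $u_{i+1}$.

This gives a skeleton $\Gamma^*$ on the same nodes, points and slots, in which each group has become a cycle of length 4 or 6. Replacing $\Gamma$ by $\Gamma^*$ is a bijection between the corresponding sets of clean configurations, and it only adds edges to the underlying simple graph. So the new count vector $z^*$ satisfies $p_{d+2a}(z^*)\ge p_{d+2a}(z)$.

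The margins in (2) at lengths 4 and 6 are $\Omega(d^3)$. Hence $z^*\le Z(R_1)$ a.a.s., and we finish as before. $\square$

*Proof of Corollary 3.* Take $G,H$ as in Theorem 1, with $s=1$ and $L$ satisfying (1). For independent Poisson variables with means $x<x'$, Chernoff's bound shows that the first exceeds the second with probability at most $e^{-(\sqrt{x'}-\sqrt x)^2}$. For $x=\lambda_\ell(d)$ and $x'=\lambda_\ell(d+1)$, this is at most
$$\eta_\ell=\exp\big(-\ell(d-1)^{\ell-2}/8\big).$$
Since $\sum_{\ell\ge3}\eta_\ell\le2\eta_3$, part 1 follows.

The event that $G$ has girth greater than $g$ has positive limiting probability. Conditioning on it gives
$$\varepsilon\,\mathbb P(H\notin\mathcal P)\le\sum_{\ell>g}\eta_\ell+o(1),$$
which proves part 2.

Suppose that part 3 fails along a subsequence. Then there are constants $g,K$ such that the following all hold with probability bounded away from zero:

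- $H$ is $q$-colorable and $G$ is not;
- $Z_\ell(G)\le K$ for $\ell\le g$;
- $Z_\ell(G)\le Z_\ell(H)$ for $g<\ell\le L$.

For $3\le\ell\le g$, modify $H$ as follows. Choose random vertices $v_1,\dots,v_\ell$, two random edges at each of them, and $\ell$ further random edges. Delete these $3\ell$ edges, add the cycle $v_1\dots v_\ell$, and pair the other $4\ell$ freed ends at random. A.a.s. the chosen pieces are far from each other and from the short cycles. In that case the result is simple and no short cycle is lost. Otherwise we do nothing.

Each choice has probability $O(n^{-2\ell})$. A graph $H'$ arises from $O(n^{2\ell}Z_\ell(H'))$ pairs consisting of a graph and a successful choice. Since $Z_\ell(H)$ has bounded second moment, events of probability $o(1)$ for $(G,H)$ still have probability $o(1)$ after the modification.

Next we show that colorability survives with probability bounded below. By [6], there is $c>0$ such that a.a.s. every independent set of $H$ has at most $(1/2-c)n$ vertices. Fix a proper coloring. With probability at least $(2c)^\ell$, it is also proper on the new cycle. Take a most frequent color among the $2\ell$ freed neighbors of the $v_i$. With probability at least $(2c)^\ell$, the further edges avoid this color. Then no color occupies more than half of the $4\ell$ ends, so one of their boundedly many pairings is proper.

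Apply the modification $K$ times for each $3\le\ell\le g$. With probability bounded away from zero, the resulting graph $H^*$ is $q$-colorable, $G$ is not, and $Z(G)\le Z(H^*)$. This contradicts Theorem 1. $\square$

## 3 Preparations for the Proof of Lemma 7

### 3.1 Avoiding Short Cycles

We work in a slightly wider setting. The $n$ vertices have at most $2\Delta$ points each. The points and edges are divided into *classes*. Each class has equally many points and slots, and this number is at least $n/(2\Delta)$.

Fix a set $\Gamma$ of $n^{o(1)}$ links, and let $\sigma$ be a uniform class-preserving bijection containing $\Gamma$. Below, $\alpha$ and $\beta$ denote class-preserving partial bijections that use no point or slot of $\Gamma$. We write $\mathbb P(\alpha)$ for $\mathbb P(\alpha\subset\sigma)$.

Call $\alpha$ *bad* if it has at most $2L$ links and becomes a cycle when all nodes of $\Gamma$ are identified. If $\Gamma$ is a union of at most $T$ disjoint short cycles, then $\sigma$ is clean with skeleton $\Gamma$ exactly when it contains no bad set.

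The following estimate uses the local lemma method of Lu and Székely [21].

**Claim 8.** *For any family $J$ of bad sets, the event $A_J$ that $\sigma$ contains none of them has probability $\exp\big(-\sum_{\alpha\in J}\mathbb P(\alpha)+o(1)\big)$.*

*Proof.* Let $\epsilon$ stand for a quantity $n^{-1+o(1)}$, not always the same one. A path with $i$ links and given ends can be chosen in at most $(3\Delta n)^{i-1}(2\Delta)^{2i}$ ways, and it has probability at most $(3\Delta/n)^i$. Hence, for any nodes $x,y$,
$$\sum\{\mathbb P(\alpha):\alpha\text{ is an $x$–$y$ path with at most $4L$ links}\}\le\epsilon. \tag{4}$$
This includes cycles through $x$ when $x=y$. Consequently, the bad sets meeting $\Gamma$ or a given node have total probability at most $\epsilon$. All bad sets together have total probability at most $n^{o(1)}$.

Let $\sigma^\alpha$ be obtained from $\sigma$ by inserting the links of $\alpha$ one at a time, each by a transposition. It has the law of $\sigma$ conditioned on $\alpha\subset\sigma$. It retains every link of $\sigma$ that shares no point or slot with $\alpha$. So if no member of $J$ shares a point or slot with $\alpha$, then $\mathbb P(A_J\mid\alpha)\le\mathbb P(A_J)$, that is, $\mathbb P(\alpha\mid A_J)\le\mathbb P(\alpha)$.

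We claim that for every $J$, and every $\alpha$ with at most $4L$ links,
$$\mathbb P(\alpha\mid A_J)\le(1+\epsilon)\mathbb P(\alpha)\le2\mathbb P(\alpha). \tag{5}$$
Let $J_1$ consist of the members of $J$ that share a point or slot with $\alpha$, and let $J_2=J\setminus J_1$. By induction on $|J|$,
$$\mathbb P(\alpha\mid A_J)\le\frac{\mathbb P(\alpha\mid A_{J_2})}{\mathbb P(A_{J_1}\mid A_{J_2})}\le\frac{\mathbb P(\alpha)}{1-2\sum_{\beta\in J_1}\mathbb P(\beta)},$$
which gives (5).

For a lower bound, let $\alpha\notin J$ be bad, and let $U$ be the set of nodes of $\alpha\cup\Gamma$. Suppose that $\sigma\in A_J$ but $\sigma^\alpha$ contains some $\beta\in J$. Then $\beta$ contains a new link, and $\beta\not\subset\alpha$.

A new link outside $\alpha$ joins a slot and a point that were both linked to $U$ in $\sigma$. In $\beta\setminus\alpha$, replace each new link by these two old links. We obtain a set of at most $4L$ links of $\sigma\setminus\Gamma$ that touches $U$ and has even degree at every node outside $U$. It therefore contains a path or cycle with its ends in $U$. By (4) and (5), this has probability at most $\epsilon$ given $A_J$. Thus
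$$\mathbb P(\alpha\mid A_J)=\mathbb P(\alpha)\frac{\mathbb P(\sigma^\alpha\in A_J)}{\mathbb P(A_J)}\ge(1-\epsilon)\mathbb P(\alpha).$$
The claim follows by exposing the members of $J$ one at a time. $\square$

Let $N_c$ be the number of points in class $c$. Let $B_{cc'}$ count the ordered pairs of distinct points that belong to one vertex and have classes $c,c'$. Put $\Lambda_{cc'}=B_{cc'}/N_c$.

A rooted oriented cycle is specified by an ordered pair of points at each of its vertices and an ordered pair of slots in each of its edges. An edge of class $c$ offers $(k-1)N_c$ choices and contributes a factor $(1+n^{-1+o(1)})N_c^{-2}$ to the probability. Choices that repeat a node or meet $\Gamma$ contribute $n^{-1+o(1)}$ in total. Therefore
$$\sum_{\alpha\text{ bad}}\mathbb P(\alpha)=\sum_{\ell\le L}\frac{(k-1)^\ell}{2\ell}\operatorname{tr}\Lambda^\ell+o(1). \tag{6}$$

*Proof of Lemma 4.* Fix the colors of the points and edges, and use them as classes. Then $\Lambda_{ij}=d_j-\mathbf 1_{i=j}$. This matrix has eigenvalues $D-1$ and $-1$, the latter with multiplicity $b-1$. So the $\ell$-th term of (6) is $\lambda_\ell(1+\delta_\ell)$.

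For each isomorphism class $c$ of colored short cycles, let $\mu_c$ be its contribution to the main term of (6). Consider a type with $z_c$ cycles of class $c$. It has $n^{o(1)}$ nodes, so the probabilities of its placements sum to $(1+o(1))\prod_c\mu_c^{z_c}/z_c!$. By Claim 8, the configuration is clean and of this type with probability
$$(1+o(1))\prod_c e^{-\mu_c}\mu_c^{z_c}/z_c! . \tag{7}$$
Since $\sum\mu_c=o(T)$, these probabilities sum to $1-o(1)$. This proves (a).

For (b), take $b=1$. A clean configuration with no cycle shorter than $\ell_0$ is simple. By (7), such configurations have total probability $(1+o(1))\exp(-\sum_{\ell<\ell_0}\lambda_\ell)$. By Claim 8, the same expression bounds the probability of simplicity from above. Dividing (7) by it proves (b). $\square$

### 3.2 The Number of Colorings

Fix a profile $\mathbf d$ with sum $D\ge r$. Fix also a colored skeleton $\Gamma$, possibly empty, with $w$ edges. Let $\sigma$ be a uniform uncolored configuration containing $\Gamma$, and let $X$ count its colorings that extend the coloring of $\Gamma$.

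Let $\chi,\chi'$ be independent uniform colorings of the points that agree with $\Gamma$ and have $d_i$ points of color $i$ at every vertex. Their *table* $t=(t_{ij})$ counts the points with $\chi=i$ and $\chi'=j$. Put
$$m_{ij}=\frac{nd_id_j}D,\qquad y_{ij}=\frac{t_{ij}-m_{ij}}{\sqrt{m_{ij}}}.$$
Call $t$ *central* if the Euclidean norm $|y|$ is at most $n^{0.1}$.

Suppose that the points are split into classes of sizes $t_c$, and that $w_c$ edges of $\Gamma$ belong to class $c$. The probability that each edge of $\sigma$ stays within one class is
$$\pi(t)=\frac{(N/k-w)!}{(N-2w)!}\prod_c\frac{(t_c-2w_c)!}{(t_c/k-w_c)!}. \tag{8}$$
We read this as zero unless every $t_c/k-w_c$ is a nonnegative integer. It follows that
$$\frac{\mathbb EX^2}{(\mathbb EX)^2}=\sum_t\nu(t),\qquad\text{where}\quad\nu(t)=\mathbb P(\text{table}=t)\,\frac{\pi(t)}{\pi(n\mathbf d)^2}.$$

**Claim 9.** *We have*
$$\sum_{t\text{ central}}\nu(t)\le(1+o(1))\exp\Big(\sum_{\ell\ge1}\lambda_\ell\delta_\ell^2\Big),\qquad\sum_{t\text{ not central}}\nu(t)\le e^{-n^{0.1}} .$$

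*Proof.* Put $\kappa=1-1/k$, $\rho=(b-1)^2$ and $I(t)=\sum t_{ij}\log(t_{ij}/m_{ij})$. Taylor's formula gives $I(t)=|y|^2/2+o(1)$ for central $t$. By convexity, $I(t)\ge n^{0.2}/3$ for all other tables.

Let $\pi_0$ denote (8) for empty $\Gamma$. We always have $\pi\le N^{2w}\pi_0$. If all $t_c\ge n/(2D)$, then
$$\pi(t)=(1+o(1))\,\pi_0(t)\prod_c(N/t_c)^{w_c}.$$
The edges of $\Gamma$ lie in the diagonal classes $(i,i)$, and $N/m_{ii}=(D/d_i)^2$. So for central $t$ these products cancel in $\pi(t)/\pi(n\mathbf d)^2$, up to a factor $1+o(1)$. Stirling's formula now gives
$$\frac{\pi(t)}{\pi(n\mathbf d)^2}=(1+o(1))\,k^{\rho/2}e^{\kappa|y|^2/2}\,\mathbf 1_{k\mid t}\qquad(t\text{ central}), \tag{9}$$
where $k\mid t$ means that $k$ divides every entry. For every $t$, the same ratio is at most $\exp(\kappa I(t)+n^{o(1)})$.

*Tables that are not central.* Put $\theta=\log D!/(D\log D)$. The permanent inequality of Bristiel and Caputo [7] states that, for a nonnegative $D\times D$ matrix $A$ and a uniform permutation $\tau$,
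$$\mathbb E\prod_xA_{x\tau(x)}\le\prod_x\Big(\frac1D\sum_{x'}A_{xx'}^{1/\theta}\Big)^{\theta}.$$
Give $A$ a total of $d_i$ rows and $d_i$ columns of color $i$. Put $(t_{ij}/m_{ij})^\theta$ in the positions with colors $(i,j)$. The right side then equals 1.

Multiplying over the vertices and applying Markov's inequality gives $\mathbb P(\text{table}=t)\le e^{-\theta I(t)}$ for empty $\Gamma$. Agreement with $\Gamma$ costs a factor of at most $D^{4w}$. There are at most $(N+1)^{b^2}$ tables. Moreover, $\theta-\kappa$ is bounded away from zero for $D\ge r$, since $\theta\to1$ as $D\to\infty$. The second assertion follows.

*Central tables.* The vector $y$ lies in the $\rho$-dimensional space
$$V=\Big\{y:\sum_j\sqrt{d_j}\,y_{ij}=0\text{ for all }i,\ \ \sum_i\sqrt{d_i}\,y_{ij}=0\text{ for all }j\Big\}.$$
It is a sum of independent contributions $y_v\in V$, one for each vertex, of norm at most $n^{-1/2+o(1)}$. For $v\notin\Gamma$, the contribution has mean zero and covariance $\frac{D}{(D-1)n}\mathrm{Id}_V$. This follows from the identity $\operatorname{Var}\sum_xA_{x\tau(x)}=\sum A_{xx'}^2/(D-1)$, valid when $A$ has zero row and column sums.

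Let $\xi$ be a standard Gaussian vector in $V$. Since $\rho\le n^{o(1)}$, for central $t$ we have
$$e^{\kappa|y|^2/2}=(1+o(1))\,\mathbb E_\xi\big[e^{\sqrt\kappa\langle\xi,y\rangle};\,|\xi|\le2n^{0.1}\big].$$
Fix $\xi$ in this ball. Expanding each vertex factor to second order gives
$$\mathbb E\,e^{\sqrt\kappa\langle\xi,y\rangle}=\exp\Big(\frac{\kappa D|\xi|^2}{2(D-1)}+o(1)\Big).$$
Tilting by $e^{\sqrt\kappa\langle\xi,y\rangle}$ keeps the vertices independent and changes each single-vertex probability by a factor $1+o(1)$.

We check that the tilted probability of $k\mid t$ is $(1+o(1))k^{-\rho}$. The margins of $t$ are divisible by $k$, so only the entries with $i,j<b$ matter. Take a character $\omega\in\mathbb Z_k^\rho$ of these entries with some $\omega_{ij}\ne0$. At a vertex outside $\Gamma$, consider the first points of $\chi$-colors $i$ and $b$. With probability at least $D^{-2}$, their $\chi'$-colors are $j$ and $b$. Exchanging these two colors changes the value of the character. So the character has tilted mean of modulus at most $1-\Omega(D^{-2})$ at this vertex, and at most $e^{-\Omega(n/D^2)}$ overall. Fourier inversion gives the stated probability.

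By (9) and Gaussian integration, the central sum is at most $1+o(1)$ times
$$k^{-\rho/2}\Big(1-\frac{\kappa D}{D-1}\Big)^{-\rho/2}=\Big(\frac{D-1}{D-k}\Big)^{\rho/2}.$$
This equals $\exp(\sum_{\ell\ge1}\lambda_\ell\delta_\ell^2)$, because $\lambda_\ell\delta_\ell^2=\frac\rho{2\ell}\big(\frac{k-1}{D-1}\big)^\ell$. $\square$

*Proof of Lemma 5.* Let $\mathcal E$ be the event that $\sigma$ is clean with skeleton $\Gamma$. Forgetting the colors gives the law of $\sigma$ on $\mathcal E$, weighted by $X$. It therefore suffices to prove
$$\frac{\mathbb E[X^2;\mathcal E]\;\mathbb P(\mathcal E)}{\mathbb E[X;\mathcal E]^2}\le1+o(1). \tag{10}$$
By Claim 8 and (6),
$$\mathbb P(\mathcal E)\sim e^{-\sum_{\ell\le L}\lambda_\ell},\qquad\frac{\mathbb E[X;\mathcal E]}{\mathbb EX}\sim e^{-\sum_{\ell\le L}\lambda_\ell(1+\delta_\ell)} .$$

For the second moment, use the pairs of colors under $\chi,\chi'$ as classes. By Hoeffding's inequality, every $B_{cc'}$ is within $n^{0.9}$ of its mean, except with probability $e^{-n^{0.7}}$. By (9) and Claim 9, this exception and the tables that are not central contribute at most $2e^{-n^{0.1}}$ to $\mathbb EX^2/(\mathbb EX)^2$.

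Let $\Lambda$ be the matrix for one coloring. A vertex outside $\Gamma$ contributes on average
$$\frac{d_id_j\Lambda_{ii'}\Lambda_{jj'}}{D(D-1)}$$
to $B_{(i,j),(i',j')}$. So for all remaining $\chi,\chi'$, the matrix in (6) is $\Lambda\otimes\Lambda/(D-1)$, up to entrywise errors $n^{-0.1+o(1)}$. Claim 8, Claim 9 and (1) now give
$$\frac{\mathbb E[X^2;\mathcal E]}{(\mathbb EX)^2}\le(1+o(1))\exp\Big(\sum_{\ell\ge1}\lambda_\ell\delta_\ell^2-\sum_{\ell\le L}\lambda_\ell(1+\delta_\ell)^2\Big).$$
The exceptional contribution is absorbed because the exponent has absolute value at most $n^{o(1)}$.

Hence the left side of (10) is at most $(1+o(1))\exp(\sum_{\ell>L}\lambda_\ell\delta_\ell^2)$. The last sum is at most $D^2\sum_{\ell>L}\big(\frac{k-1}{D-1}\big)^\ell$, which tends to zero uniformly over $D>k$. $\square$

*Proof of Lemma 6.* Use the profile $(D',D-D')$. Take a skeleton $\Gamma$ with count vector $z$. For each $\ell$, color $z'_\ell$ of its cycles of length $\ell$ entirely with color 1, and the others entirely with color 2. Fix the colors of all points and edges, and let $\sigma_1,\sigma_2$ be the independent uniform bijections in the two colors that extend $\Gamma$.

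Let $\mathcal E$ be the event that there is no bad set, and $\mathcal E_1$ the event that $\sigma_1$ contains none. Put $Y=\mathbb P(\mathcal E\mid\sigma_1)$. Let $a$ be the total probability of the bad sets within color 1, and $a'$ that of the other bad sets. Claim 8 gives
$$\mathbb P(\mathcal E_1)\sim e^{-a},\qquad\mathbb EY\sim e^{-a-a'},\qquad\mathbb EY^2\sim e^{-a-2a'} .$$
For the last estimate, add a third class that duplicates the second, together with its part of $\Gamma$. Then apply Claim 8 to the bad sets lying in classes $\{1,2\}$ or in classes $\{1,3\}$.

Thus $Y$ has relative variance $o(1)$ on $\mathcal E_1$, and it vanishes elsewhere. So the laws of $\sigma_1$ given $\mathcal E$ and given $\mathcal E_1$ are close.

Given $\mathcal E_1$, and up to relabeling, $\sigma_1$ is uniform among clean configurations with count vector $z'$ that carry a sequence of $u\le n^{o(1)}$ marked vertices. These are the vertices of the cycles of color 2. They must be more than $2L$ links away from each other and from the skeleton of $\sigma_1$. Every such configuration has $(1-o(1))n^u$ admissible markings. Therefore
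$$\mathbb P(\sigma_1\in\mathcal P\mid\mathcal E)=p_{D'}(z')+o(1).$$
By Lemma 5, the whole configuration has $\mathcal P$ with conditional probability $p_D(z)+o(1)$. Since $\mathcal P$ is increasing, the lemma follows. $\square$

## 4 Proof of Lemma 7

### 4.1 Levels and Resampling

The *level* of an irreducible representation of $S_N$ is $N$ minus the length of the first row of its diagram. Suppose that $S_N$ acts on a finite probability space and preserves the measure. Each function $u$ then splits into orthogonal components $u_j$ of level $j$. Linear maps that commute with the action preserve levels.

We use two standard facts. First, on $S_N$ itself, a function of level $j$ is a polynomial of degree at most $j$ in the indicators of links [12]. Second, with $\tau$ running over all transpositions,
$$\sum_jj\|u_j\|_2^2\le\frac1N\sum_\tau\|u-u\circ\tau\|_2^2 . \tag{11}$$
Indeed, $\sum_\tau\tau$ acts on an irreducible representation as the sum of the contents of its diagram [9]. At level $j$, this sum is at most $N(N-j-1)/2$.

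**Claim 10.** *Fix the colors of the points and edges. Consider a polynomial of degree at most $L/3$ in the link indicators that is invariant under color-preserving relabelings. It is constant on the clean configurations of each type.*

*Proof.* Let $j=\lfloor L/3\rfloor$. Averaging over relabelings writes the polynomial as a linear combination of counts of colored subgraphs with at most $j$ links. These counts are determined by the multiset of rooted balls of radius $j$. This is immediate for connected subgraphs. It follows for the others by multiplying the counts of their components and subtracting overlaps, using induction on the number of components.

In a clean configuration, a ball whose center is farther than $j$ from $\Gamma$ is a tree. That tree is determined by the kind and color of its center. All other balls lie within distance $2j$ of $\Gamma$. Since $4j+1\le2L$, this region consists of $\Gamma$ with disjoint trees attached, and the profile determines those trees. So the type determines the multiset of balls. $\square$

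Call a random subset $S$ of a finite set $E$ *$K$-tame* if it satisfies the following conditions, and still does after conditioning on any one event $e\in S$ of positive probability.

- Every element belongs to $S$ with probability either $0$ or at least $1/K$.
- For all real $(a_e)$, we have $\operatorname{Var}\sum_{e\in S}a_e\le K\sum_e a_e^2$.

The second condition is a form of spectral independence [3].

**Claim 11.** *If $S$ is $K$-tame and $\phi$ is a function of $S$, then*
$$\sum_e\big(\mathbb E[\phi\mid e\in S]-\mathbb E\phi\big)^2\le K^3\,\mathbb E\phi^2,$$
$$\sum_{e\ne e'}\big(\mathbb E[\phi\mid e,e'\in S]-\mathbb E\phi\big)^2\le4K^4|E|\,\mathbb E\phi^2 .$$
*The sums run over conditions of positive probability.*

*Proof.* Put $a_e=\operatorname{Cov}(\phi,\mathbf 1_{e\in S})$. Then
$$\sum a_e^2=\operatorname{Cov}\Big(\phi,\sum_{e\in S}a_e\Big)\le\Big(K\,\mathbb E\phi^2\sum a_e^2\Big)^{1/2}.$$
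This gives the first bound, because the $e$-th difference equals $a_e/\mathbb P(e\in S)$. For the second, insert $\mathbb E[\phi\mid e\in S]$, apply the first bound twice, and use $\mathbb E[\phi^2\mid e\in S]\le K\mathbb E\phi^2$. $\square$

**Claim 12.** *Let $M$ be a uniform perfect matching. Obtain $W$ from it by deleting a uniform set of $a\ge cn$ edges, where $c>0$ is constant. If $g(M)$ has level $j\ge1$ under $S_n$, then*
$$\|\mathbb E[g\mid W]\|_2=O(j^{-2})\,\|g\|_2 .$$

*Proof.* Delete the edges in four rounds of nearly equal size. Consider one round, which takes a uniform partial matching $W'$ to $W'\setminus S$. Given $W'$, the set $S$ is uniform among the subsets of a fixed size $\Omega(n)$, so it is $O(1)$-tame. For a function $\phi$ of the smaller matching, put
$$A\phi(W')=\mathbb E[\phi(W'\setminus S)\mid W'].$$

A transposition $\tau$ of vertices touches at most two edges of $W'$. Conditional on the touched edges being deleted, the remainder has the same law whether we start from $W'$ or from $\tau W'$. So $|A\phi(W')-A\phi(\tau W')|$ is at most the sum of the absolute values of two differences from Claim 11, one for $W'$ and one for $\tau W'$.

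Each single edge is touched by $O(n)$ transpositions, and each pair of edges by $O(1)$. Thus the right side of (11) for $A\phi$ is $O(\|\phi\|_2^2)$. It follows that $A$ and its adjoint have norm $O(j^{-1/2})$ on level $j$. The map $g\mapsto\mathbb E[g\mid W]$ is the product of four such adjoints. $\square$

### 4.2 Adding Several Matchings

The next claim shows that averaging over some summands smooths a function in another summand. The function need not be invariant under vertex permutations.

**Claim 13.** *Let $M_1,\dots,M_r$ be independent uniform perfect matchings. Let $f$ be any function of their sum, and put $h=\mathbb E[f\mid M_1]$. Then*
$$\sum_jj\|h_j\|_2^2\le C(k)\operatorname{Var}f .$$

*Proof.* Let $\sigma$ be the uncolored configuration formed by the matchings. It suffices to show that, for $g$ of level $j\ge1$,
$$\big\|\mathbb E[g(M_1)\mid\sigma]\big\|_2^2=O(1/j)\,\|g\|_2^2 . \tag{12}$$
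Indeed, taking adjoints then gives $j\|h_j\|_2^2=O(\|f_j\|_2^2)$, and $\sum_{j\ge1}\|f_j\|_2^2\le\operatorname{Var}f$.

Use Section 3.2 with $D=r$, profile $(1,\dots,1)$ and empty $\Gamma$. Write $\mathbb E_0$ for expectation over a uniform configuration. Our $\sigma$ has density $Y=X/\mathbb E_0X$ with respect to the uniform law. Let $Y_g$ be the sum of $g(M_1)$ over all colorings of the configuration, divided by $\mathbb E_0X$. Then $\mathbb E[g(M_1)\mid\sigma]=Y_g/Y$.

The event $Y<1/j$ has probability at most $1/j$ for our $\sigma$. This event is invariant, and $S_n$ acts transitively on perfect matchings, so it is independent of $M_1$. By Jensen's inequality, it contributes at most $\|g\|_2^2/j$ to (12).

The complementary event contributes at most
$$j\,\mathbb E_0Y_g^2=j\sum_t\nu(t)\,\mathbb E_t\big[g(M_1)g(M_1')\big]. \tag{13}$$
Here $\mathbb E_t$ is uniform over configurations equipped with two colorings whose table is $t$, and $M_1,M_1'$ are the two first color classes. By symmetry, each of them is a uniform perfect matching. So every expectation in (13) is at most $\|g\|_2^2$.

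Suppose that $t$ is central. Let $S$ consist of the edges with color 1 in the first coloring and color 2 in the second. Then $|S|=t_{12}/k=\Omega(n)$. Condition on both colorings and on all links outside $S$. This determines $M_1'$ and $W=M_1\setminus S$, while $S$ remains a uniform perfect matching of its vertex set.

We may therefore replace $g(M_1)$ by its average over all completions of $W$. By symmetry, $W$ is uniform among matchings of its size. Claim 12 and the Cauchy–Schwarz inequality bound the expectation in (13) by $O(j^{-2})\|g\|_2^2$.

By Claim 9, the sum (13) is at most $j\big(O(j^{-2})+e^{-n^{0.1}}\big)\|g\|_2^2$. Since $j\le n$, this proves (12). $\square$

*Proof of Lemma 7(a).* Put
$$f^{(i)}=\mathbb P(H\notin\mathcal P\mid M_1,\dots,M_i),\qquad v_i=\|f^{(i)}-f^{(i-1)}\|_2^2 .$$
Each $f^{(i)}$ depends only on $M_1+\dots+M_i$, and $\sum v_i\le1$.

The sequence $v_i$ is nondecreasing. To see this, subtract from $f^{(i+1)}$ its average over $M_i$. By symmetry, the result has squared norm $v_{i+1}$. Its average over $M_{i+1}$ is $f^{(i)}-f^{(i-1)}$. Consequently,
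$$v_{d+r-1}\le\frac1{s-r+2}=O(1/s).$$

Let $h=f^{(d)}$. Fix $i\le d$, and condition on the other matchings among the first $d$. Apply Claim 13 to $f^{(d+r-1)}$, viewed as a function of $M_i+M_{d+1}+\dots+M_{d+r-1}$. By the Efron–Stein inequality and symmetry, its conditional variance has mean at most $rv_{d+r-1}$.

Decompose $h$ according to its levels $\mathbf j=(j_1,\dots,j_d)$ in the $d$ matchings. Summing the resulting bounds over $i$ gives
$$\sum_{\mathbf j}(j_1+\dots+j_d)\|h_{\mathbf j}\|_2^2=O(d/s)=o(L).$$
So $h$ is within $o(1)$, in the 2-norm, of its projection onto total level at most $L/3$. This projection is an invariant polynomial of degree at most $L/3$. By Claim 10 and Lemma 4, there is a function $h^*$ of the type of $G$, with values in $[0,1]$, such that $\mathbb E|h-h^*|=o(1)$. We set $h^*=0$ when $G$ is not clean.

Since $\mathcal P$ is increasing, $h=0$ whenever $G\in\mathcal P$. Lemma 5 therefore gives
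$$o(1)=\mathbb E[h^*;\,G\in\mathcal P]=\mathbb E[h^*\,p_d(Z(G))]+o(1).$$
Replacing $h^*$ by $h$, we obtain
$$\mathbb E[p_d(Z(G));\,H\notin\mathcal P]=o(1). \tag{14}$$
The colored configuration $H$ is a.a.s. clean, and then its type determines $Z(G)$. Conditioning on this type and applying Lemma 5 turns (14) into the assertion. $\square$

### 4.3 Adding One Matching

*Proof of Lemma 7(b).* Again it suffices to prove (14). All constants may now depend on $d$.

Use Section 3.2 with profile $(d,1)$ and empty $\Gamma$, and put $Y=X/\mathbb E_0X$ as before. We compare two laws on pairs $(G,S)$, where $S$ is a matching in a configuration $G$ of degree $d$.

- Under $Q$, choose uniformly a configuration of degree $d+1$ with two colorings. Let $G,G'$ be their first color classes, and let $S=G\setminus G'$.
- Under $Q'$, a pair $(G,S)$ has probability proportional to $d^{|S|}$.

*Step 1: Contiguity.* We show that $Q$ and $Q'$ are mutually contiguous, and that their marginals on $G$ are mutually contiguous with the uniform law.

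Given $|S|=m$, both laws are uniform on pairs. Under $Q$, a pair has weight proportional to $(2m-1)!!\,(n-2m-1)!!$. This is because the added perfect matching must match the vertices covered by $S$ among themselves. The expected number $e_m$ of $m$-edge matchings in a uniform configuration satisfies
$$\frac{e_{m+1}}{e_m}=\frac{d^2(n-2m)(n-2m-1)}{(2m+2)(dn-2m-1)} .$$

Put $x=2m/n$. The ratios of consecutive probabilities of $m$ under $Q$ and $Q'$ are, respectively,
$$\frac{d^2(1-x)}{d-x}\qquad\text{and}\qquad\frac{d^3(1-x)^2}{x(d-x)},$$
up to factors $1+O(1/n)$ on compact subsets of $(0,1)$. The exact ratios exceed 1 near $x=0$ and are below 1 near $x=1$. Both displayed functions are decreasing and cross 1 at $x=d/(d+1)$ with nonzero derivative. So the two laws of $m$ satisfy Gaussian local limit theorems with a common center and scale of order $\sqrt n$. Hence $Q$ and $Q'$ are mutually contiguous.

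Next we check that $Y^2$ is uniformly integrable under $\mathbb E_0$, by the usual small subgraph conditioning argument. Let $Y'$ be $\mathbb E_0[Y\mid Z_1,\dots,Z_{L_0}]$, set to zero outside a fixed finite set of count vectors. By Lemma 4, $Y'$ is bounded. Moreover, $\lim\mathbb E_0Y'^2$ can be made arbitrarily close to $\exp(\sum\lambda_\ell\delta_\ell^2)$ by enlarging $L_0$ and the finite set. Claim 9 then makes
$$\mathbb E_0(Y-Y')^2=\mathbb E_0Y^2-\mathbb E_0Y'^2$$
arbitrarily small for large $n$. This gives uniform integrability.

For the pair $G\subset H$ of the lemma and any family $B$ of multigraphs,
$$Q(G\in B)=\frac{\mathbb E[Y(H);\,G\in B]}{\mathbb E_0Y^2}.$$
Here $G$ is uniform and $H$ has density $Y$. Thus $Y(H)$ is uniformly integrable, and $\mathbb P(Y(H)<\eta)\le\eta$ for every $\eta>0$. These two facts give contiguity in both directions.

*Step 2: Tameness.* Under $Q'$ and given $G$, the matching $S$ follows the monomer–dimer law with edge weight $d$. We show that it is $O(1)$-tame, using disagreement paths as in [5].

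Removing a vertex decreases the partition function by a factor of at most $1+d^2$. So each vertex is unmatched with probability at least $1/(1+d^2)$. Likewise, each edge other than a loop is used with probability at least $d/(1+d^2)^2$. These bounds hold in every subgraph of $G$.

Take an independent copy $S'$ of $S$, and let $K_e$ be the component of $S\triangle S'$ containing $e$, possibly empty. Follow $K_e$ from $e$, first in one direction and then in the other. At each step, the unexplored part of the relevant matching has the monomer–dimer law on a subgraph. The path therefore stops with conditional probability at least $1/(1+d^2)$, and $\mathbb E|K_e|=O(1)$.

Exchanging $S$ and $S'$ on one component preserves their joint law. Hence the cross terms between components vanish, and
$$\operatorname{Var}\sum_{e\in S}a_e=\frac12\,\mathbb E\sum_K\Big(\sum_{e\in K\cap S}a_e-\sum_{e\in K\cap S'}a_e\Big)^2\le\frac12\sum_ea_e^2\,\mathbb E|K_e| .$$
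Conditioning on $e\in S$ just removes the ends of $e$. This proves tameness.

*Step 3: Smoothing.* Put
$$\psi(z)=Q'(G\in\mathcal P\mid Z(G)=z),\qquad g(G)=\mathbf 1_{G\in\mathcal P}-\psi(Z(G)).$$
Then $|g|\le1$, and under $Q'$ the function $g$ is orthogonal to every function of $Z(G)$.

Write $W=G\setminus S$. Let $\bar g(W)$ be the average of $g$ over all completions of $W$ by a perfect matching of its vertices of degree $d-1$. Define
$$u(G)=\mathbb E_{Q'}[\bar g(W)\mid G].$$

We apply (11) to $u$ under the uniform law, with $S_{dn}$ acting on the points. Suppose that $\tau$ exchanges points in two vertex-disjoint edges, neither of them a loop. Conditional on both edges being in $S$, the law of $W$ is the same for $G$ and for $\tau G$. By Step 2 and Claim 11, these transpositions contribute $O(1)$ to the right side of (11). The expected number of other transpositions is $O(n)$, so they also contribute $O(1)$.

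Thus $u$ is within $O(L^{-1/2})$, in the 2-norm, of an invariant polynomial of degree at most $L/3$. By Claim 10 and Lemma 4, there is a function $u^*$ of $Z(G)$ with $|u^*|\le1$ such that $u-u^*\to0$ in probability. By Step 1, this also holds under $Q'$. Since $\bar g(W)=\mathbb E_{Q'}[g\mid W]$, we get
$$\mathbb E_{Q'}\bar g(W)^2=\mathbb E_{Q'}[gu]=\mathbb E_{Q'}[gu^*]+o(1)=o(1).$$
By Step 1 again, $\mathbb E_Q\bar g(W)^2=o(1)$.

*Step 4: Conclusion.* Define $Y_g$ as in Claim 13, now summing $g(G)$ over the colorings. Under $Q$ and given $W$, the multigraphs $G$ and $G'$ are independent uniform completions of $W$. Therefore
$$\mathbb E_0Y_g^2=\mathbb E_0Y^2\cdot\mathbb E_Q[g(G)g(G')]=\mathbb E_0Y^2\cdot\mathbb E_Q\bar g(W)^2=o(1).$$
For the pair in the lemma, this gives $|\mathbb E[g(G);H\notin\mathcal P]|\le\mathbb E_0|Y_g|=o(1)$. Since $\mathcal P$ is increasing, it follows that
$$\mathbb E[\psi(Z(G));\,H\notin\mathcal P]=o(1).$$

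Choose $\eta\to0$ so slowly that $\mathbb P(\psi(Z(G))>\eta,\ H\notin\mathcal P)\to0$. By the definition of $\psi$,
$$Q'\big(G\in\mathcal P,\ \psi(Z(G))\le\eta\big)\le\eta.$$
Step 1 and Lemma 4 turn this into $\mathbb E[p_d(Z(G));\,\psi(Z(G))\le\eta]\to0$. Together, these two estimates give (14). $\square$

## 5 Concluding Remarks

The cycle condition in Theorem 1 cannot be dropped, because each property $\{Z_\ell\ge x\}$ is increasing. Taking $\ell=3$ and $x$ midway between the two means shows that the constant $3/8$ in Corollary 3 is optimal as $d\to\infty$.

For $k\ge3$, the Poisson variable approximating $Z_2$ has standard deviation of order $d$. Its mean changes by only $O(d)$ when the degree increases by a constant. So Theorem 2 requires $s\to\infty$ in this case.

To see that the term $d\log d/\log n$ is needed, let $k=2$, fix $K>0$, and take $1\ll j\ll d$ with $3\mid j$. Choose an even $n\sim e^Kd^j/4$, so that $j\sim\log n/\log d$. Let $X$ count the copies of the graph formed by three internally disjoint paths of length $j/3$ with common ends.

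By McKay's estimates [22], a given graph of bounded degree with $e\le2j$ edges lies in $\mathbb R(n,d)$ with probability $(1+o(1))(d/n)^e$. Hence
$$\mathbb EX\sim\frac{d^j}{12n}\to\frac{e^{-K}}3 .$$
Consider two distinct copies whose intersection has $c\ge1$ components. There are $j^{O(c)}$ intersection patterns. Each contributes $O(n^{-c})$ to $\mathbb EX^2$ if the intersection is a forest, and $O(n^{1-c}d^{-2j/3})$ otherwise. So $\mathbb EX^2=O(1)$, and $\mathbb P(X>0)$ is bounded away from zero.

At degree $d+\lfloor Kd/j\rfloor$, the mean of $X$ is still at most $1/3+o(1)$. Thus no constant multiple of $d\log d/\log n$ suffices in Theorem 2.

We have not treated $n$ that are not divisible by $k$, where perfect matchings are unavailable. We also do not claim that $r$ is optimal for $k\ge3$. For graphs, we expect that the constant 6 can be replaced by 1.

**Conjecture.** *Let $k=2$ and $1\ll d\ll\log n/\log\log n$. An increasing property that holds for $\mathbb R(n,d)$ with probability bounded away from zero holds a.a.s. for $\mathbb R(n,d+1)$.*

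By Corollary 3 and a diagonal argument, this is true when $d\to\infty$ sufficiently slowly.
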